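\documentclass[10pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\Oh}{\mathcal{O}}
\newcommand{\eps}{\varepsilon}
\newcommand{\sm}{\setminus}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\title{Lean decompositions in single-exponential time}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We give a deterministic algorithm that computes a $k$-lean tree decomposition of a graph with
$n$ vertices and $m$ edges in time $2^{\Oh(k)}n^{\Oh(1)}$. Such a decomposition has adhesions of
size at most $k$, and its bags are $(i,i)$-unbreakable for all $i\le k$, so this answers a question of
Cygan et al. We also give randomized algorithms for the same task with running times
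\begin{itemize}
\item $2^{\Oh(k/\eps)}n^{1+\eps}+\Oh(m)$, for every fixed $0<\eps\le1$, and
\item $2^{\Oh(k\log k)}\,n\log^{\Oh(1)}n+\Oh(m)$.
\end{itemize}
The main ingredient is a sampling procedure that recovers many components attached to a common
separator while paying only once for each vertex of the separator.
\end{abstract}

\section{Introduction}

Many parameterized algorithms for cut problems first split the graph along small separators into
parts that no small separator can split further. Decompositions of this kind were introduced
in~\cite{CLPPS} to solve \textsc{Minimum Bisection}.

A \emph{separation} of $G$ is a pair $(A,B)$ with $A\cup B=V(G)$ and no edge between $A\sm B$ and
$B\sm A$. Its \emph{order} is $|A\cap B|$. A vertex set is \emph{$(q,k)$-unbreakable} if no
separation of order at most $k$ has more than $q$ of its vertices in each of $A$ and $B$. In a tree
decomposition $(\mathcal T,\beta)$, the \emph{adhesion} of an edge $tt'$ is $\beta(t)\cap\beta(t')$.

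Cygan, Komosa, Lokshtanov, Pilipczuk, Pilipczuk, Saurabh, and Wahlstr\"om~\cite{CKL} computed, in time
$2^{\Oh(k\log k)}n^{\Oh(1)}$, a tree decomposition with adhesions of size at most $k$ whose bags are
$(i,i)$-unbreakable for all $i\le k$. They asked whether time $2^{\Oh(k)}n^{\Oh(1)}$ is possible. Their
guarantee is the case $t_1=t_2$ of the following bounded version of the leanness of Thomas~\cite{Thomas}.

\begin{definition}[leanness]
A \emph{witness} for $(\mathcal T,\beta)$ consists of nodes $t_1,t_2$, possibly equal, and a separation
$(A_1,A_2)$ of order $\ell\le k$ such that $|A_i\cap\beta(t_i)|>\ell$ for $i=1,2$ and every adhesion on
the path from $t_1$ to $t_2$ has more than $\ell$ vertices. The decomposition is \emph{$k$-lean} if its
adhesions have size at most $k$ and it has no witness.\footnote{In the convention
of~\cite{CDHH,Kor}, this is called $(k+1)$-lean.}
\end{definition}

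Later work went in two directions. The first improves the dependence on the graph size. Anand, Lee,
Li, Long, and Saranurak~\cite{ALLLS} obtained $(\Oh(k/\eps),k)$-unbreakable bags and adhesions of size
$\Oh(k/\eps)$ in time $(k/\eps)^{\Oh(k/\eps)}m^{1+\eps}$. Korhonen~\cite{Kor} computed $k$-lean
decompositions in time $k^{\Oh(k^2)}n+\Oh(m)$. Anand, Lee, Long, and Saranurak~\cite{ALLS} obtained
$(5k,k)$-unbreakable bags and adhesions of size $4k$ in time $k^{\Oh(k)}m\log^{\Oh(1)}n$. They named a
$k$-lean decomposition in time $k^{\Oh(k)}m$, or even $2^{\Oh(k)}m$, as the final goal.

The second direction improves the dependence on $k$. Anand, Kipouridis, and W\k{e}grzycki~\cite{AKW}
and Kumabe~\cite{Kum} reached time $2^{\Oh(k)}n^{\Oh(1)}$, but with adhesions of size $2k$ and with bags
that are unbreakable only by \emph{edge} cuts, with $q=3k$ and $q=2k$ respectively. Both papers leave the
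question of~\cite{CKL} open.

\paragraph{Our results}
We answer this question affirmatively, and for full leanness. Throughout, $k\ge1$.

\begin{theorem}\label{thm:main}
A $k$-lean tree decomposition of an $n$-vertex graph can be computed deterministically in time
$2^{\Oh(k)}n^{\Oh(1)}$.
\end{theorem}

Any tree decomposition can be made compact in polynomial time while replacing bags and adhesions by
subsets~\cite[Lemma~2.3]{CKL}. Hence the main theorem of~\cite{CKL} holds as stated there, with
$2^{\Oh(k)}$ in place of $2^{\Oh(k\log k)}$. With randomization, we can also bring the polynomial factor
close to linear.

\begin{theorem}\label{thm:fast}
A $k$-lean tree decomposition of a graph with $n$ vertices and $m$ edges can be computed, with high
probability, in each of the following running times:
\begin{enumerate}
\item[(a)] $2^{\Oh(k/\eps)}n^{1+\eps}+\Oh(m)$, for every fixed $0<\eps\le1$;
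\item[(b)] $2^{\Oh(k\log k)}\,n\log^{\Oh(1)}n+\Oh(m)$.
\end{enumerate}
\end{theorem}

Part (b) meets the first goal of~\cite{ALLS} up to logarithmic factors. Part (a) meets the second up to
a factor $n^\eps$, with a constant in the exponent that depends on $\eps$. We do not reach time
$2^{\Oh(k)}m$, and Korhonen's algorithm remains the only one that is linear for fixed $k$. We also do not
claim the logarithmic depth or the subtree unbreakability of~\cite{ALLLS,ALLS}.

\paragraph{Our techniques}
Bags of size $\Oh(k)$ are handled by brute force and the refinement step of Bellenbaum and
Diestel~\cite{BD}. A large bag $S$ fails to be unbreakable when some set $L$ with at most $k$ neighbors
contains more vertices of $S$ than it has neighbors outside $S$. One then wants to replace $S$ by
$(S\sm L)\cup N(L)$, as in~\cite{ALLLS}. For edge cuts $L$ can be taken connected, which is what
\cite{AKW,Kum} exploit. For vertex separators it may consist of $k$ components that share their neighbors.

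We never decide whether such an $L$ exists. Instead we accept a set with arbitrarily many neighbors,
provided that each of its components has at most $k$. Given a family of candidate components that are
pairwise disjoint and nonadjacent, such a set is found by bipartite matching. This use of Hall's theorem
follows the permissive local search of Gaspers et al.~\cite{Gaspers}.

The main task is to sample a family that contains all components of $L$ with probability $2^{-\Oh(k)}$.
This is a form of the random sampling of important separators of Marx and Razgon~\cite{MR}, for which the
best known probability is $k^{-\Oh(k)}$~\cite{Chu}. We use the fact that the components of $L$ are marked
by $\Oh(k)$ vertices of $S$. We go through the neighborhood sizes from large to small and delete what has
been found, so each vertex of $N(L)$ is paid for a constant number of times. The deletions destroy the
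importance of $N(L)$. We therefore first only enclose $N(L)$ in sets with few exits, and locate it exactly
in one final step.

For Theorem~\ref{thm:fast} we follow~\cite{Kor,ALLS} in using well-linked sets to reduce to graphs where
all relevant components have size $2^{\Oh(k)}$. We then maintain the sampled families and the Hall
condition dynamically.

\section{Preliminaries}

We write $V=V(G)$, and $N(U)$, $N[U]$ for open and closed neighborhoods. Connectivity and components of
a vertex set refer to the subgraph it induces. Sets $U,U'$ \emph{touch} if $N[U]\cap U'\ne\emptyset$. The
\emph{volume} of $U$ is $|U|$ plus the number of edges meeting $U$. The \emph{torso} $G_U$ is $G[N[U]]$
with $N(U)$ made into a clique. The function $|N(\cdot)|$ is submodular.

\paragraph{Important sets}
Let $H$ be a graph and $T,\Omega\subseteq V(H)$. The \emph{cost} of a set $C$ is
$c(C)=|N_H(C)|+|C\cap T|$. A connected set $C\subseteq\Omega$ is \emph{$T$-important in $\Omega$} if every
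connected $C'$ with $C\subsetneq C'\subseteq\Omega$ has larger cost. We omit $\Omega$ when it is $V(H)$.
Every connected subset of $\Omega$ extends to such a set without increasing the cost.

\begin{lemma}[\cite{Marx,CLL}]\label{lem:imp}
A vertex $v\in\Omega$ lies in at most $4^c$ sets of cost at most $c$ that are $T$-important in $\Omega$.
They can be listed in time $2^{\Oh(c)}$ times the volume of $\Omega$.
\end{lemma}

Indeed, add a sink $\tau$, join it to $N_H(\Omega)$, and join it to every vertex of $T \cap \Omega$ by a path of length
two. The sets in question are the $v$-sides of the important $v$--$\tau$ separators. Charging for
terminals through a sink is also used in~\cite{AKW,Kum}.

\paragraph{Derandomization}
A \emph{rectangle} in $[a]^d$ is a product of $d$ subsets of $[a]$.

\begin{lemma}[\cite{LLSZ}]\label{lem:hit}
In time $(ad/\rho)^{\Oh(1)}$ one can construct $(a\log d/\rho)^{\Oh(1)}$ points that hit every rectangle
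in $[a]^d$ with at least $\rho a^d$ points.
\end{lemma}

\paragraph{Roots and chips}
Let $k\le q=\Oh(k)$. A \emph{root} is a $(q,k)$-unbreakable set $R$ with $|R|>3q$. Given a root, a set $L$
is \emph{small} if $|N(L)|\le k$ and $|N[L]\cap R|\le q$. A \emph{chip} is a nonempty connected small set.
A small set $L$ is \emph{closed} if there is no small $L'\supsetneq L$ with $|N(L')|\le|N(L)|$ all of
whose components meet $L$. Inclusion-wise maximal chips are closed.

\begin{lemma}\label{lem:small}
\begin{enumerate}
\item[(i)] If $(A,B)$ has order at most $k$ and $|(A\sm B)\cap R|\le2q$, then $|A\cap R|\le q$. In
particular, a union of two small sets is small if it has at most $k$ neighbors.
\item[(ii)] Every union of components of a closed set is closed.
\item[(iii)] Let $C$ be a component of a closed set, and let $L'$ be a union of other components,
possibly empty. Then $C$ is $R$-important in the graph $G-N(L')$.
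\end{enumerate}
\end{lemma}
\begin{proof}
In (i), $B$ contains more than $q$ vertices of $R$, and $R$ is unbreakable.

For (ii), let $L_1$ be a union of components of a closed set $L$, and suppose that $L_2\supsetneq L_1$
shows that $L_1$ is not closed. We have $N(L_1)\subseteq N(L\cap L_2)$, so submodularity gives
$|N(L\cup L_2)|\le|N(L)|$. By (i) and the closedness of $L$, we get $L_2\subseteq L$. Every component of
$L_2$ meets $L_1$, so $L_2=L_1$, a contradiction.

For (iii), suppose that a connected $C'\supsetneq C$ has no larger cost in $G-N(L')$. Then
$|N(L'\cup C')|\le|N(L'\cup C)|$ and $|(L'\cup C')\cap R|\le q+k$. By (i), the set $L'\cup C'$ is small.
So $L'\cup C$ is not closed, contrary to (ii).
\end{proof}

By (iii), every vertex lies in at most $4^{k+q}$ maximal chips, and all maximal chips can be listed in
time $2^{\Oh(k)}n^{\Oh(1)}$. Let $\Omega_v$ be the union of the chips containing $v$, and let $Q\ge k$ be
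an upper bound on the size of a chip. Then $|\Omega_v|\le2^{\Oh(k)}Q$, and vertices of chips have degree
at most $2Q$.

\paragraph{Central sets}
For $S\subseteq V$, the \emph{surplus} of a set $L$ is $|L\cap S|-|N(L)\sm S|=|N[L]\cap S|-|N(L)|$. We
call $S$ \emph{central} if
\begin{enumerate}
\item[(C1)] every component of $G-S$ is a chip, and
\item[(C2)] no small set has positive surplus.
\end{enumerate}
Condition (C2) is equivalent to $|A\cap S|\le|A\cap B|$ for all separations $(A,B)$ of order at most $k$
with $|A\cap R|\le q$. A \emph{violator} is a closed set with positive surplus such that no union of fewer
of its components has positive surplus.

\begin{lemma}\label{lem:viol}
If (C2) fails, then there is a violator. A violator $L$ has at most $k+1$ components, and each of them
meets $S$. If no chip contains more than $k$ vertices of $S$, then $|L\cap S|\le2k$.
\end{lemma}
\begin{proof}
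Let $L_0$ be small with positive surplus. A maximal small $L_1\supseteq L_0$ with $|N(L_1)|\le|N(L_0)|$ is
closed and has positive surplus. By Lemma~\ref{lem:small}(ii), a minimal union of its components with
positive surplus is a violator. Dropping a component disjoint from $S$ does not decrease the surplus.
Dropping any component of a violator leaves at most $k$ vertices of $S$. The remaining claims follow.
\end{proof}

\section{Constructing a lean decomposition: Proof of Theorem~\ref{thm:main}}

\subsection{Refinement step}

The surgery below is due to Bellenbaum and Diestel~\cite{BD}. The potential is a variant of the one
in~\cite{CKL}, adapted to witnesses with two distinct nodes.

\begin{lemma}\label{lem:refine}
In time $2^{\Oh(k)}n^{\Oh(1)}$ one can find either a $k$-lean tree decomposition of $G$ or a
$(k,k)$-unbreakable set of size $3k+1$.
\end{lemma}
\begin{proof}
We start with a single bag and keep all adhesions of size at most $k$. We contract an edge of the tree
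whenever one of its two bags contains the other, so there are at most $n$ nodes.

If some bag has more than $3k$ vertices, take $3k+1$ of them and test whether they form a
$(k,k)$-unbreakable set, using $2^{\Oh(k)}$ minimum cut computations. Either we stop, or we get a witness
with $t_1=t_2$. If all bags have at most $3k$ vertices, try all pairs of nodes and all subsets of their
bags. Either we stop, or we get a witness whose path is as short as possible. In both cases, replace the
separation by one of minimum order that has $A_i\cap\beta(t_i)$ on side $i$ for $i=1,2$. Call it
$(A_1,A_2)$ again, and put $W=A_1\cap A_2$ and $\ell=|W|$. Let $P$ be the path from $t_1$ to $t_2$.

For $i=1,2$, root a copy of the tree at $t_{3-i}$. Let $\gamma(t)$ be the union of the bags in the subtree
of $t$, and let $\sigma(t)$ be the adhesion above $t$. Define
$\beta_i(t)=(\beta(t)\cap A_i)\cup(\gamma(t)\cap W)$. This is a tree decomposition of $G[A_i]$ whose root
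bag contains $W$. Joining the two roots gives a tree decomposition of $G$ in which the new edge has
adhesion $W$.

Let $t$ be a non-root node of copy $i$. Its adhesion is
$\sigma_i(t)=(\sigma(t)\cap A_i)\cup(\gamma(t)\cap W)$, and
\begin{equation}\label{eq:new}
\beta_i(t)\sm\sigma_i(t)=(\beta(t)\sm\sigma(t))\sm A_{3-i}.
\end{equation}
The separation $\bigl(A_i\cup\gamma(t),\,A_{3-i}\sm(\gamma(t)\sm\sigma(t))\bigr)$ has order
$\ell+|\sigma(t)|-|\sigma_i(t)|$. This is at least $\ell$ by the choice of $(A_1,A_2)$, so
$|\sigma_i(t)|\le|\sigma(t)|$. If $t$ lies on $P$, the inequality is strict: otherwise this separation,
the parent of $t$, and $t_{3-i}$ would form a witness with a shorter path. Finally, the root bag of copy
$i$ has size
\begin{equation}\label{eq:root}
|\beta(t_{3-i})\sm A_{3-i}|+\ell\le|\beta(t_{3-i})|-1 .
\end{equation}

Let $f(x)=2^x$ for $x\le3k$ and $f(x)=8^k(x-3k+1)$ for $x\ge3k$. This function is increasing and convex.
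Let $\Phi$ be the sum of $f$ over all bag sizes minus the sum of $f$ over all adhesion sizes. It is a
positive integer, it is initially at most $8^kn$, and contractions do not change it. It suffices to show
that the surgery decreases $\Phi$.

A node $t$ outside $P$ has the same parent in both copies. By~\eqref{eq:new} and convexity, its two copies
together contribute at most $f(|\beta(t)|)-f(|\sigma(t)|)$. The new edge contributes $-f(\ell)<0$. It
remains to check that the two copies of $P$ contribute no more than $P$.

If $t_1\ne t_2$, all bags have size at most $3k$. By~\eqref{eq:new} and strictness, a non-root node $t$ of
$P$ contributes, in one copy, at most
$f(|\beta(t)|-1)-f(|\sigma(t)|-1)=\frac12\bigl(f(|\beta(t)|)-f(|\sigma(t)|)\bigr)$. By~\eqref{eq:root},
the contribution of the root is also at least halved. So each copy of $P$ contributes at most half as
much as $P$.

If $t_1=t_2$, a bag of size $s$ is replaced by bags of sizes $b\le a\le s-1$ with $a+b\le s+2k$. If
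$b\le3k$, then $f(b)\le f(s)-f(s-1)\le f(s)-f(a)$. Otherwise $f(a)+f(b)\le8^k(s-4k+2)\le f(s)$.
\end{proof}

\subsection{Capturing a closed set}

From now on, a root $R$ and the list of maximal chips are given. A \emph{packing} is a family of pairwise
non-touching chips. It \emph{captures} $L$ if it contains every component of $L$. For $X\subseteq V$, an
\emph{$X$-target} is a closed set $L$ such that $|L\cap X|\le2k$ and every component of $L$ meets $X$.

\begin{lemma}\label{lem:capture}
Let $X\subseteq V$ be given.
\begin{enumerate}
\item[(a)] In time $2^{\Oh(k)}Q^{\Oh(1)}|X|$ one can sample a packing of chips meeting $X$ that captures
any fixed $X$-target with probability $2^{-\Oh(k)}$.
\item[(b)] In deterministic time $2^{\Oh(k)}n^{\Oh(1)}$ one can list packings such that every $X$-target
is captured by one of them.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $\Omega=\bigcup_{x\in X}\Omega_x$. For the analysis, fix an $X$-target $L$ and let $Z=N(L)$. Note that
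$L\subseteq\Omega$.

\paragraph{Phase 1: enclosing the separator.}
We maintain an induced subgraph $H$ of $G$, a set $M$ of \emph{marked} vertices, and a set $F\subseteq M$
of \emph{freed} vertices. Initially $H=G[\Omega]$, $F=N(\Omega)$, and $M=F\cup X\cup R$. The
\emph{terminals} are $T=M\cap V(H)$, and costs refer to the current $H$ and $T$.

A \emph{cell} is a terminal $t$ together with a set $K\ni t$ of cost at most $5k+q$ that is $T$-important
in $\Omega_t\cap V(H)$. We denote the cell by $K$. Its \emph{ports} are the $c(K)$ vertices of
$(K\cap T)\cup N_H(K)$. We perform the following round for each power of two $b\le k$, in decreasing order.
\begin{enumerate}
\item Select each cell $K$ independently with probability $64^{-c(K)}/b$. Let $U$ be the union of the
selected cells.
\item Mark all vertices of $N_H(U)$, and free each of them independently with probability $1/2$. Delete
$U$ and the newly freed vertices from $H$.
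\end{enumerate}
A neighbor of $U$ that stays in $H$ is marked. Hence, at all times,
\begin{equation}\label{eq:inv}
\text{an unmarked vertex of $H$ has all its neighbors in }V(H)\cup F.
\end{equation}

\begin{claim}\label{cl:one}
With probability $2^{-\Oh(k)}$, the following holds after Phase~1. We have $F\cap L=\emptyset$ and
$|M\cap L|=\Oh(k)$, and there is a set $P\subseteq M$ of size $\Oh(k)$ such that $N(D)\subseteq P\cup F$
for every component $D$ of $\Omega\sm M$ that meets $Z$.
\end{claim}
\begin{proof}
Call the components of $L\cap V(H)$ \emph{pieces}. Their neighbors in $H$ belong to $Z$. We define when a
round is \emph{successful}, and maintain the following as long as all rounds are successful. At the start
of round $b$, every piece contains a terminal and has fewer than $2b$ neighbors in $H$. Moreover,
$F\cap L=\emptyset$ and $|M\cap L|\le4k+q$. This holds initially.

In round $b$, greedily choose a maximal sequence of pieces $C_1,\dots,C_p$ in which each $C_i$ has at
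least $b$ neighbors in $H$ that are not neighbors of an earlier one. Each $C_i$ is contained in a chip,
contains a terminal, and has cost at most $5k+q$. So there is a cell $K_i\supseteq C_i$ whose terminal
lies in $C_i$ and which satisfies $c(K_i)\le c(C_i)$. Call these cells \emph{designated}. Let $B$ consist
of $Z$, the terminals in $L$, and the ports of the designated cells. The round is successful if
\begin{enumerate}
\item[(S1)] all designated cells are selected, and no other selected cell meets $B$;
\item[(S2)] all vertices of $N_H(U)\cap Z$ are freed, and no vertex of $N_H(U)\cap L$ is freed.
\end{enumerate}

Consider a successful round. A selected cell that is not designated is connected, avoids $Z$, and has its
terminal outside $L$. It therefore does not touch $L$.

Let $z_b=|Z\cap N_H[U]|$. These $z_b$ vertices are all deleted, so $\sum_bz_b\le k$. They include every
$N_H(C_i)$, so
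\[
pb\le z_b\qquad\text{and}\qquad\sum_i|N_H(C_i)|\le2z_b .
\]
By the maximality of the sequence, every remaining piece has fewer than $b$ neighbors. A new piece is
either an old piece or contains a vertex of $N_H(U)$, so it contains a terminal. The newly marked vertices
of $L$ lie in the sets $N_H(K_i)$. We have $|N_H(K_i)|\le|N_H(C_i)|$, because $K_i$ contains all terminals
of $C_i$ and has no larger cost. Thus at most $2k$ vertices of $L$ become marked over all rounds, in
addition to the initial $2k+q$. This proves the invariant.

Put $w_b=\sum_ic(C_i)$. The chosen pieces are deleted, so they are disjoint over all rounds. Therefore
\[
\sum_bw_b\le2k+(4k+q)=\Oh(k).
\]
In particular $|B|=\Oh(k)$ in each round, and the set $P$ of all ports of designated cells, over all
rounds, has size $\Oh(k)$.

We next bound the probability. Suppose that a cell of cost $c$ contains a vertex $v$. Its terminal then
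lies in a $T$-important set of $H$ that contains $v$ and has cost at most $c$. By Lemma~\ref{lem:imp},
there are at most $c4^c$ such terminals, and each has at most $4^c$ cells of cost $c$. So the selection
probabilities of all cells containing $v$ sum to at most
\[
\frac1b\sum_{c\ge1}c\,16^c\,64^{-c}\le\frac1b .
\]
Using $1-x\ge4^{-x}$ for $0\le x\le1/2$, and $b\le c(C_i)$, we see that (S1) has probability at least
$2^{-7w_b}4^{-|B|/b}$. Given the selection, (S2) has probability at least $2^{-w_b-z_b}$. Since
$\sum_b1/b\le2$, the product of these conditional probabilities along every successful run is at least
$2^{-\Oh(k)}$. By backward induction on the steps, the same bound holds for the probability that all
rounds are successful.

It remains to check the last assertion. After the round $b=1$, no piece has a neighbor in $H$. Whenever a
vertex of $L$ is deleted, its neighbors in $Z$ are deleted too. So all of $Z$ has left $H$. Let $D$ be a
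component of $\Omega\sm M$ containing some $z\in Z$. As $z$ is unmarked, it was deleted inside a
designated cell. Let $U^*$ be the union of the designated cells of that round. The other selected cells
avoid their ports, so $N_H(U^*)\subseteq N_H(U)$, and all these vertices were marked.
By~\eqref{eq:inv}, the unmarked vertices of $U^*$ have neighbors only in $U^*\cup N_H(U^*)\cup F$. No
vertex of $U^*$ is marked later. Hence $D\subseteq U^*$ and $N(D)\subseteq P\cup F$.
\end{proof}

\paragraph{Phase 2: locating the separator.}
Label each vertex of $M\sm F$ \emph{in}, \emph{cut}, or \emph{out}, and each vertex of $F$ \emph{cut} or
\emph{out}, uniformly and independently.

For a component $D$ of $\Omega\sm M$, let $H_D$ be $G[D]$ with a new vertex $v_D$ joined to all vertices
that have an \emph{in} neighbor. Let $\Omega^D$ consist of $v_D$ and the vertices of $D$ with no
\emph{out} neighbor. List the sets containing $v_D$ that are $\emptyset$-important in $\Omega^D$ and have
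cost between $1$ and $k$. Choose at most one of them, a set of cost $c$ with probability $8^{-c}$. By
Lemma~\ref{lem:imp}, these probabilities sum to at most $1$. Let $Z_D$ be the neighborhood in $H_D$ of the
chosen set, or $\emptyset$ if none is chosen.

Let $Y$ consist of all sets $Z_D$ and all marked vertices not labeled \emph{in}. We output the components
of $\Omega\sm Y$ that meet $X$ and are chips. They form a packing. By Lemma~\ref{lem:imp}, both phases run
in the time stated in (a). The next claim finishes the proof of (a).

\begin{claim}
Given the conclusion of Claim~\ref{cl:one}, we have $Z\subseteq Y$ and $L\cap Y=\emptyset$ with
probability $2^{-\Oh(k)}$.
\end{claim}
\begin{proof}
We require that $M\cap L$ is labeled \emph{in}, $M\cap Z$ is labeled \emph{cut}, and $P\sm N[L]$ is
labeled \emph{out}. Every component of $L$ has a marked vertex, so for each $D$ the set
$C=\{v_D\}\cup(L\cap D)$ is connected in $H_D$. It is also contained in $\Omega^D$. If $D\subseteq L$,
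then $C$ is all of $H_D$, and $Z_D=\emptyset$. If $D$ is disjoint from $N[L]$, then $Z_D$ does not matter.

Otherwise $D$ meets $Z$. The \emph{in} neighbors of $D$ are then exactly $N(D)\cap L$, so
$N_{H_D}(C)=Z\cap D$. Let $O^*=N(D)\sm N[L]$. Suppose that a connected set $C'\supsetneq C$ of $H_D$ has no
neighbor in $O^*$ in $G$, and that $|N_{H_D}(C')|\le|Z\cap D|$. Then $L'=L\cup(C'\cap D)$ satisfies
$|N(L')|\le|Z|$ and $N[L']\subseteq N[L]\cup D$. It is small because $D\cap R=\emptyset$, and all its
components meet $L$. This contradicts the closedness of $L$.

Consequently, $Z\cap D$ is the unique minimum cut between $C$ and the sinks $O^*$, where the vertices of
$D\sm C$ have capacity one. Take a maximum integral flow. For each $z\in Z\cap D$, lifting the capacity of
$z$ creates an augmenting path. Let $O_D\subseteq O^*$ consist of the ends of the flow paths and the end
of one augmenting path for each $z$. Then $|O_D|\le2|Z\cap D|$. We also require that $O_D$ is labeled
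\emph{out}.

Now every connected $C'$ with $C\subsetneq C'\subseteq\Omega^D$ contains some $z\in Z\cap D$. Its
neighborhood cuts the flow augmented for $z$, so it has more than $|Z\cap D|$ vertices. Thus $C$ is on the
list of $D$, and $Z_D=Z\cap D$ with probability $8^{-|Z\cap D|}$. The sets $D$ are disjoint. So we have
prescribed $\Oh(k)$ labels in total, and all these choices are correct with probability at least $8^{-k}$.
\end{proof}

\paragraph{Derandomization.}
There are $\Oh(\log k)$ random steps. Given the past, step $i$ succeeds when its $2^{\Oh(k)}n$ independent
variables fall into a certain rectangle. Let $\rho_i$ be the probability of this rectangle, rounded down
to a power of two. Every successful run has $\prod_i\rho_i\ge2^{-\Oh(k)}$, so we can branch over the
$2^{\Oh(k)}$ possible sequences $(\rho_i)$.

A cell with selection probability below $\rho_i$ cannot be designated, and we never select it. The
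variables of step $i$ can then be taken uniform over an alphabet of size $\Oh(1/\rho_i)$, or $8^k$ in the
last step. We branch over the points given by Lemma~\ref{lem:hit}. The total number of branches is
$2^{\Oh(k)}(k+\log n)^{\Oh(\log k)}\le2^{\Oh(k)}n$, which proves (b).
\end{proof}

\subsection{Finding a central set}

The next lemma lets us use a packing regardless of how many neighbors its union has.

\begin{lemma}\label{lem:exchange}
Let $S$ satisfy (C1), and let $C_1,\dots,C_p$ be a packing whose union $L_0$ has surplus $s>0$. In time
$pQ^{\Oh(1)}$ one can change $S$ within $N[L_0]$ so that (C1) still holds and $|S|$ decreases by at least
$s$.
\end{lemma}
\begin{proof}
For $L\subseteq L_0$, let $S_L=(S\sm L)\cup N(L)$. Start with $L=L_0$, for which $|S_L|=|S|-s$. As long as
it decreases $|S_L|$, replace $L$ by $L\cup C_i$ for some $i$, or by $L\sm N[D]$ for some component $D$ of
$G-S$. Return $S_L$.

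There are at most $|L_0|\le pQ$ steps. A vertex outside all chips belongs to every $S_L$, and the other
vertices have degree at most $2Q$. So a step can be evaluated in time $Q^{\Oh(1)}$, and it affects the
gain of only $Q^{\Oh(1)}$ other steps. This gives the running time.

For the final $L$, we have
\[
S_{L\cup C_i}\subseteq(S_L\sm C_i)\cup(N(C_i)\sm N(L)),\qquad
S_{L\sm N[D]}\subseteq(S_L\sm D)\cup(N(D)\cap L).
\]
Since no step applies, $|C_i\cap N(L)|\le|N(C_i)\sm N(L)|$ and $|D\cap N(L)|\le|N(D)\cap L|$. As the chips
$C_i$ do not touch, it follows that
\begin{align*}
|N(L\cap C_i)|&\le|C_i\cap N(L)|+|N(C_i)\cap N(L)|\le|N(C_i)|\le k,\\
|N(D\sm N[L])|&\le|D\cap N(L)|+|N(D)\sm L|\le|N(D)|\le k .
\end{align*}
Every component of $G-S_L$ is a component of some $L\cap C_i$ or of some $D\sm N[L]$. It lies inside a
chip and has at most $k$ neighbors, so it is a chip.
\end{proof}

The \emph{incidence graph} of a packing is the bipartite graph that joins each vertex of $C\cap S$ to all
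vertices of $N(C)\sm S$, for every chip $C$ of the packing. We call the vertices of the sets $C\cap S$
\emph{clients}. If a set $J$ of clients has $|J|-s$ neighbors in this graph, then the chips meeting $J$
have a union of surplus at least $s$.

\begin{lemma}\label{lem:central}
Given a root, a central set can be found in deterministic time $2^{\Oh(k)}n^{\Oh(1)}$.
\end{lemma}
\begin{proof}
Start with $S=V$. If a maximal chip contains more than $k$ vertices of $S$, apply
Lemma~\ref{lem:exchange} to this chip. Otherwise, apply Lemma~\ref{lem:capture}(b) with $X=S$. For each
packing, use a maximum matching to look for a set $J$ of clients with fewer than $|J|$ neighbors. If we
find one, apply Lemma~\ref{lem:exchange} to the chips meeting $J$. Each iteration decreases $|S|$.

Suppose that the process stops and (C2) fails. By Lemma~\ref{lem:viol}, there is a violator $L$, and it is
an $S$-target. In a packing that captures $L$, the set $J=L\cap S$ has fewer than $|J|$ neighbors, a
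contradiction.
\end{proof}

\subsection{The algorithm}

\begin{lemma}\label{lem:glue}
Let $S$ be central. Then $|S|>k$. For each component $D$ of $G-S$, take a $k$-lean decomposition of $G_D$,
and join a node $t_D$ whose bag contains $N(D)$ to a new node with bag $S$. The result is a $k$-lean
decomposition of $G$.
\end{lemma}
\begin{proof}
If $|S|\le k$, then adding the components of $G-S$ one at a time and using Lemma~\ref{lem:small}(i) shows
that $V\sm S$ is small. This gives $|R|\le q+k$, a contradiction.

The construction yields a tree decomposition with adhesions of size at most $k$. Suppose that
$(t_1,t_2,A,B)$ is a witness of order $\ell$. By symmetry, assume $|A\cap R|\le q$. By (C2) we have
$|A\cap S|\le\ell$, so $t_1$ belongs to the decomposition of some $G_D$. The orders of
\[
\bigl(A\cup N[D],\,B\sm D\bigr)\qquad\text{and}\qquad\bigl(A\cap N[D],\,B\cup(V\sm D)\bigr)
\]
sum to $\ell+|N(D)|$. The first has order at least $|N(D)|$: otherwise, as $N(D)\subseteq S$, it would
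contradict Lemma~\ref{lem:small}(i) and (C2). So the second has order at most $\ell$. Its second side
contains $N(D)$, so it restricts to a separation of $G_D$.

If $t_2$ belongs to the decomposition of $G_D$, we get a witness in $G_D$ for $t_1$ and $t_2$. Otherwise
$N(D)$ is an adhesion on the path, so $|N(D)|>\ell$, and we get a witness in $G_D$ for $t_1$ and $t_D$.
Both cases are impossible.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Apply Lemma~\ref{lem:refine}. If it does not return a decomposition, it returns a root with $q=k$. Find a
central set $S$ by Lemma~\ref{lem:central}, recurse on the torsos $G_D$, and apply Lemma~\ref{lem:glue}.
We have $|N[D]|-k\le|D|$ and $\sum_D|D|<n-k$. By induction, at most $n$ calls are made on graphs with more
than $k$ vertices. Each has at most $n$ children, and the other calls have none.
\end{proof}

\section{Faster algorithms: Proof of Theorem~\ref{thm:fast}}

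We use four further known results.
\begin{enumerate}
\item[(K1)] In linear time one can find a spanning subgraph with at most $(k+1)n$ edges that has the same
separations of order at most $k$~\cite{NI}. Its $k$-lean decompositions are $k$-lean decompositions of the
original graph; see~\cite[Section~2.1]{Kor}.
\item[(K2)] There is $q=\Theta(k)$, $q\ge k$, such that a random set $R$ of $4q$ vertices has the
following property with constant probability: every connected set $C$ with $|N(C)|\le k$ satisfies
$\bigl||C\cap R|/|R|-|C|/n\bigr|\le1/10$~\cite{FM}; see also~\cite[Theorem~1.4]{ALLS25}.
\item[(K3)] Given a vertex $\tau$, the important $v$--$\tau$ separators of size at most $c$ can be listed
for all $v$ in total time $2^{\Oh(c)}(n+m)\log^{\Oh(1)}n$, with high probability~\cite{ALLS}.
\item[(K4)] In time $2^{\Oh(s)}n\log n$ one can construct $2^{\Oh(s)}\log n$ subsets of an $n$-element set
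whose intersections with any $s$ elements realize all $2^s$ subsets~\cite{NSS}.
\end{enumerate}
In recursive calls, logarithms and error probabilities refer to the size of the original input. For (K3)
this is achieved by repeating and taking the majority answer.

\subsection{Well-linked sets}

Call $U$ \emph{well-linked} if every separation $(A,B)$ of $G[N[U]]$ has order at least
$\min(|A\cap N(U)|,|B\cap N(U)|)$. The following facts are versions of tools from~\cite{Kor,ALLS}. We
prove them in the form we need.

\begin{lemma}\label{lem:wl}
\begin{enumerate}
\item[(i)] Let $U$ be well-linked, and let $(A,B)$ be a separation with $|A\cap N(U)|\le|B\cap N(U)|$.
Then the order of $(A\sm U,B\cup N[U])$ is at most that of $(A,B)$.
\item[(ii)] If $U$ is well-linked, any two vertices of $N(U)$ are joined by a path with all inner vertices
in $U$.
\item[(iii)] If $|N(U)|\le b$, then in time $2^{\Oh(b)}$ times the volume of $U$ one can discard at most
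$b2^b$ vertices of $U$ and split the rest into at most $2^b$ pairwise non-touching well-linked sets.
\item[(iv)] Let $V$ be the disjoint union of $U$, $W$, $U'$, where $U,U'$ are well-linked,
$N(U)=N(U')=W$, and $|W|\le k$. Joining $k$-lean decompositions of $G_U$ and $G_{U'}$ at nodes whose bags
contain $W$ gives a $k$-lean decomposition of $G$.
\end{enumerate}
\end{lemma}
\begin{proof}
In (i), the part $A\cap B\cap N[U]$ of the separator is replaced by $A\cap N(U)$, which is no larger.

If (ii) fails for $u$ and $v$, then $N(U)\sm\{u,v\}$ separates them in $G[N[U]]$. This gives a separation
of order $|N(U)|-2$ with $|N(U)|-1$ vertices of $N(U)$ on each side.

For (iii), test well-linkedness by $2^{\Oh(b)}$ minimum cut computations. If $(A,B)$ violates it, discard
$U\cap A\cap B$ and recurse on $U\sm A$ and $U\sm B$. Both have fewer neighbors than $U$.

For (iv), consider a witness $(t_1,t_2,A,B)$ of order $\ell$. If both nodes belong to the same
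decomposition, say that of $G_U$, apply (i) to $U'$. This puts $W$ on one side and gives a witness in
$G_U$. Otherwise $|W|>\ell$. By symmetry, assume that $|A\cap W|\le|B\cap W|$ and that $t_1$ belongs to
the decomposition of $G_U$. Then $(A\sm U',B\cup N[U'])$ gives a witness in $G_U$ for $t_1$ and the
joining node.
\end{proof}

\subsection{Bounding the size of chips}

A similar reduction appears in~\cite{ALLS}. We need one that preserves central sets exactly.

\begin{lemma}\label{lem:reduce}
Given $G$ and a root $R$ of size $\Oh(k)$, in time $2^{\Oh(k)}(n+m)\log^{\Oh(1)}n$ one can compute, with
high probability, a graph $G'$ with $R\subseteq V(G')\subseteq V$ and the list of its maximal chips, such
that $R$ is a root of $G'$, all chips of $G'$ have size $2^{\Oh(k)}$, and every central set of $G'$ is
central in $G$.
\end{lemma}
\begin{proof}
We first list the maximal chips of $G$. Apply (K3) with $c=k+q$ to the graph described after
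Lemma~\ref{lem:imp}, with $T=R$. Each $R$-important set appears on the list of each of its vertices. We
recover it by one graph search and then cross it off these lists. Every vertex lies in $2^{\Oh(k)}$ such
sets, so in time $2^{\Oh(k)}(n+m)$ we can recover all of them and keep the maximal chips.

A maximal chip touching another maximal chip $C$ contains a vertex of $N(C)$. So $C$ touches $2^{\Oh(k)}$
maximal chips. Start with $U_C=C$ for each $C$. For any two sets we have
\[
|N(U\sm N[U'])|+|N(U'\sm N[U])|\le|N(U)|+|N(U')| .
\]
So for each touching pair in turn, we can remove from one of the two current sets the closed neighborhood
of the other, without increasing its number of neighbors. Afterwards the sets $U_C$ are pairwise
non-touching and have at most $k$ neighbors each. Let $N^*$ be the union of the neighborhoods of all
maximal chips. Every step preserves that $N(U_C)\subseteq N^*$ for all $C$, and that every vertex of a
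chip lies in $N^*$ or in some $U_C$.

Apply Lemma~\ref{lem:wl}(iii) to each $U_C\sm R$, with $b=k+q$. Let $\mathcal U$ be the resulting family
of pairwise non-touching well-linked sets. Obtain $G'$ by deleting each $U\in\mathcal U$ and making $N(U)$
a clique. Let $V'=V(G')$. A vertex of $V'$ in a maximal chip $C$ lies in $R$, or in $N(C')$, or was
discarded from $U_{C'}$, for some maximal chip $C'$ touching $C$. Hence $|C\cap V'|\le2^{\Oh(k)}$.

Every separation of $G'$ extends to one of $G$ with the same separator, so $R$ is a root of $G'$. By
Lemma~\ref{lem:wl}(ii), for $Z\subseteq V'$ the components of $G'-Z$ are the nonempty intersections of
$V'$ with the components of $G-Z$. Thus every chip $C'$ of $G'$ equals $C\cap V'$ for a chip $C$ of $G$
with $N_G(C)\subseteq N_{G'}(C')$. In particular $|C'|\le2^{\Oh(k)}$. We list the maximal chips of $G'$ as
we did for $G$.

Let $S$ be central in $G'$. Let $(A,B)$ be a separation of $G$ of order at most $k$ with $|A\cap R|\le q$.
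Applying Lemma~\ref{lem:wl}(i) to each $U\in\mathcal U$ gives a separation $(A',B')$ of $G'$, of no larger
order, with $A\cap V'\subseteq A'$ and $B\cap V'\subseteq B'$. Then $|B'\cap R|>q$, so $|A'\cap R|\le q$.
Hence $|A\cap S|\le|A'\cap S|\le|A'\cap B'|\le|A\cap B|$, which proves (C2) in $G$.

A component of $G-S$ that meets $V'$ corresponds to a chip of $G'$, so it is a chip. Any other component
$D$ lies in a member of $\mathcal U$, and hence in a chip $C$. Then $N(D)\subseteq N[C]\cap S$, and this
set has at most $k$ vertices by (C2). So $D$ is a chip as well.
\end{proof}

\subsection{Finding a central set quickly}

We detect failures of Hall's condition with the load balancing method used by Sawlani and Wang~\cite{SW}
for dynamic densest subgraphs.

\begin{lemma}\label{lem:load}
Consider a bipartite graph with at most $n$ vertices on each side and maximum degree $\Delta$, in which
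clients are inserted and deleted together with their edges. Put $\lambda=(k\Delta\log n)^{\Oh(1)}$. In
amortized time $\lambda$ per update one can maintain a flag that is raised whenever some nonempty set $J$
of clients has $|J|\ge(1+1/k)|N(J)|$. When the flag is raised, one can find a nonempty set $J'$ of clients
with $|J'|-|N(J')|\ge|J'|/(5k)$, in time $\lambda|J'|$.
\end{lemma}
\begin{proof}
A client without neighbors raises the flag and serves as $J'$. Let $\delta=1/k$, $h=\lceil5k\ln n\rceil$,
and $\mu=4kh$. Every other client places $\mu$ tokens on its neighbors. The \emph{load} of a vertex is the
number of tokens on it. Whenever a client can move a token to a neighbor whose load is smaller by at least
two, it does so. A move decreases the sum of squared loads, and an update increases this sum by
$\Oh(\Delta\mu^2)$. This gives the update time.

We raise the flag if some vertex $v$ has load at least $(1+\delta)\mu$. Such a vertex exists whenever $J$
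does. Let $U_0=\{v\}$, let $J_i$ be the set of clients with a token on $U_i$, and let $U_{i+1}=N(J_i)$.
For $i\le h$, all loads in $U_i$ are at least $(1+\delta)\mu-i\ge(1+3\delta/4)\mu$, and
$U_i\subseteq U_{i+1}$. Some $i\le h$ satisfies $|U_{i+1}|\le(1+\delta/4)|U_i|$. For the first such $i$,
\[
|J_i|\ge(1+3\delta/4)|U_i|\ge(1+\delta/4)|N(J_i)|,
\]
and we return $J'=J_i$.
\end{proof}

\begin{lemma}\label{lem:fastcentral}
Suppose that a root and the list of maximal chips are given, and that $Q=2^{\Oh(k)}$. A central set can be
found
\begin{enumerate}
\item[(a)] with high probability in time $2^{\Oh(dk)}n^{1+1/d}\log^{\Oh(d)}n$, for any integer $d\ge1$;
\item[(b)] deterministically in time $2^{\Oh(k\log k)}n$.
\end{enumerate}
\end{lemma}
\begin{proof}
Both algorithms start with $S=V$ and repeatedly apply Lemma~\ref{lem:exchange}; we call an application an
\emph{exchange}. A vertex \emph{changes} when it enters or leaves $S$. Such a vertex lies in a chip, so it
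has degree at most $2Q$.

\paragraph{Part (a).}
We group the changes by age, in the manner of Bentley and Saxe~\cite{BS}. We keep sets $B_1,\dots,B_d$
with $|B_j|\le n^{j/d}$. Initially $B_d=V$ and the others are empty. After an exchange that changes a set
$\Gamma$, take the least $j$ for which $\Gamma\cup B_1\cup\dots\cup B_j$ has at most $n^{j/d}$ vertices.
Make this union the new $B_j$, empty the lower levels, and \emph{rebuild} level $j$. Level $d$ is also
built at the start.

To rebuild level $j$, set $X_j=S\cap\bigcup_{v\in B_j}\Omega_v$ and sample $2^{\Oh(k)}\log n$ packings by
Lemma~\ref{lem:capture}(a) with $X=X_j$. Empty levels have empty packings. An $X_j$-target $L$ is
determined by $N(L)$ and $L\cap X_j$, so there are $n^{\Oh(k)}$ targets. With high probability, each of
them is captured by one of the packings.

Take the family from (K4) for the universe $[d]\times V$ and $s=3dk$. A \emph{view} consists of one
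packing index for each level and one set $\Lambda$ from this family. There are $2^{\Oh(dk)}\log^{\Oh(d)}n$
views. A \emph{candidate} of a view is a pair $(j,C)$ such that $C$ belongs to the chosen packing of level
$j$, $C$ meets $S$, and $(j,\min C)\in\Lambda$; here the minimum refers to a fixed order of $V$. A
candidate is \emph{active} if it touches no other candidate. The active candidates form a packing. For
every view, we maintain the incidence graph of this packing by Lemma~\ref{lem:load}. Its degrees are
$Q^{\Oh(1)}$. Changing one vertex, or adding or removing one chip of a packing, causes $(dQ)^{\Oh(1)}$
updates in each view.

We also maintain $|C\cap S|$ for every maximal chip $C$. If one of these numbers exceeds $k$, we make an
exchange with that chip. Otherwise, if some view has its flag raised, we make an exchange with the chips
meeting the returned set $J'$. If neither applies, we stop.

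Suppose that (C2) fails when we stop. By Lemma~\ref{lem:viol}, there is a violator $L$ with
$|L\cap S|\le2k$. The sets $B_j$ cover $V$. Assign each component $C$ of $L$ to the least $j$ such that
$B_j$ meets $C$. No vertex of $C$ has changed since level $j$ was last rebuilt, because such a vertex
would now lie in a lower level. Also $C\subseteq\Omega_v$ for $v\in B_j\cap C$. Hence
$C\cap X_j=C\cap S$. By Lemma~\ref{lem:small}(ii), the components assigned to $j$ form an $X_j$-target.
Choose a packing of level $j$ that captures it.

A chip that meets both $S$ and $N[L]$ contains a vertex of $N(L)\cup(L\cap S)$. So each chosen packing has
at most $3k$ such chips. Among these at most $3dk$ pairs $(j,C)$, some $\Lambda$ admits exactly the
components of $L$ at their assigned levels. In this view all components of $L$ are active. The set
$J=L\cap S$ satisfies $|J|>|N(J)|$ and $|N(J)|\le k$, so the flag is raised, a contradiction.

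For the running time, an exchange with $p$ chips decreases $|S|$ by at least $p/(5k)$ and changes at most
$2pQ$ vertices. The time for finding $J'$ is charged to the same decrease. So there are $\Oh(kQn)$ changes
in total. When level $j$ is rebuilt, at least $n^{(j-1)/d}$ vertices come from $\Gamma$ and the lower
levels, and each change moves up at most $d$ times. The sizes $|B_j|$ therefore sum to
$\Oh(dkQn^{1+1/d})$ over all rebuilds. Since $|X_j|\le2^{\Oh(k)}Q|B_j|$, the bound follows.

\paragraph{Part (b).}
Here we use local branching, in the spirit of~\cite{Kor,ALLS}. We keep a queue such that every violator
contains a queued vertex. Initially all vertices of chips are queued.

Let $u$ be queued, and suppose that a violator $L$ contains $u$. Let $L'$ be a union of some but not all
components of $L$, including the one that contains $u$. The surplus is additive over two groups of
components with no common neighbor outside $S$. So, by the minimality of $L$, another component $C$ of $L$
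has a neighbor $z\in N(L')\sm S$. Let $D$ be the component of $G-S$ containing $z$. The set $C$ is
connected and meets both $N[D]$ and $S$, so it contains a vertex $t\in N(D)$. There are at most $k^2$
choices for $z$ and $t$. By Lemma~\ref{lem:small}(iii), $C$ is $R$-important in $\Omega_t\sm N(L')$, in
the graph $G-N(L')$. Likewise, the first component is $R$-important in $\Omega_u$.

Thus $L$ can be built in at most $k+1$ steps. A step of cost $c$ has at most $k^24^c$ options, and the
costs sum to at most $k+q$. We try all $2^{\Oh(k\log k)}$ such sequences. If one of them gives a packing
with positive surplus, we make an exchange, and queue all vertices of chips that are equal or adjacent to
a changed vertex. Otherwise we remove $u$ from the queue. Whether $L$ is a violator depends only on
$S\cap N[L]$, so the invariant is preserved. There are at most $n$ exchanges, and each queues $Q^{\Oh(1)}$
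vertices. When the queue is empty, $S$ is central by Lemma~\ref{lem:viol}.
\end{proof}

\subsection{The algorithm}

\begin{proof}[Proof of Theorem~\ref{thm:fast}]
Consider a recursive call on a graph $G$ with $\nu$ vertices. If $\nu\le2^{c_0k}$, for a large constant
$c_0$, use Theorem~\ref{thm:main}; this takes time $2^{\Oh(k)}$. Otherwise, sparsify $G$ by (K1), sample
$R$ as in (K2), and test in time $2^{\Oh(k)}\nu$ whether $R$ is $(q,k)$-unbreakable. Assume that $R$ has
the property in (K2). If one of the size bounds below fails, we sample again.

\paragraph{Case 1: $R$ is unbreakable.}
Then $R$ is a root, and by (K2) every chip has fewer than $0.9\nu$ vertices. Find a central set $S$ by
Lemmas~\ref{lem:reduce} and~\ref{lem:fastcentral}. Recurse on the torsos of the components of $G-S$, and
apply Lemma~\ref{lem:glue}.

\paragraph{Case 2: $R$ is not unbreakable.}
We have found a set $Z$ of at most $k$ vertices such that every component of $G-Z$ contains fewer than
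$3q$ vertices of $R$. By (K2), each component has fewer than $0.9\nu$ vertices. Divide the components into
two groups with at least $\nu/20$ vertices each. Lemma~\ref{lem:wl}(iii) gives well-linked sets $U_1$ and
$U_2$, one in each group, of size at least $\nu/2^{k+5}$.

Take a separation $(A_1,A_2)$ of minimum order with $N[U_i]\subseteq A_i$, and put $W=A_1\cap A_2$. Then
$|W|\le k$. By minimality, $U_i\subseteq A_i\sm W$ and $N(A_i\sm W)=W$. By Menger's theorem, $G[A_i]$
contains $|W|$ disjoint paths from $W$ to $N[U_i]$.

We check that $A_i\sm W$ is well-linked. Let $(A,B)$ be a separation of $G[A_i]$. By
Lemma~\ref{lem:wl}(i), and after swapping the sides if needed, $(A\sm U_i,B\cup N[U_i])$ has no larger
order. Its separator meets each of the paths that start in $A\cap W$. So $|A\cap B|\ge|A\cap W|$, as
required. Recurse on the torsos of $A_1\sm W$ and $A_2\sm W$, and apply Lemma~\ref{lem:wl}(iv).

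\paragraph{Running time.}
In both cases, each child has at most $(1-2^{-k-5})\nu$ vertices, so the recursion has depth
$\Oh(2^k\log n)$. The numbers $\max(\nu'-k,0)$, where $\nu'$ ranges over the sizes of the children, sum to
at most $\nu-k$. Hence the calls at one depth that are not base cases have $\Oh(n)$ vertices in total, and
they have $\Oh(n)$ children. Apart from the first sparsification, the total time is therefore at most
$2^{\Oh(k)}\log^{\Oh(1)}n$ times the bound of Lemma~\ref{lem:fastcentral}. Part (a) follows with
$d=\lceil2/\eps\rceil$, and part (b) follows directly.
\end{proof}

\section{Conclusions}

We have shown that $k$-lean decompositions can be computed in single-exponential time, and that with
randomization the dependence on the graph size can be made $n^{1+\eps}$. Three questions remain.

First, is time $2^{\Oh(k)}m$ possible, even up to logarithmic factors? We lose the factor $n^\eps$ only
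because the packings of Lemma~\ref{lem:capture} depend on $X$ and have to be rebuilt as $S$ changes. A
version of that lemma that works for all closed sets, without $X$ and in near-linear time, would remove
this loss. We do not know whether it holds.

Second, can the algorithms of Theorem~\ref{thm:fast} be made deterministic?

Third, our algorithm constructs unbreakable bags but does not recognize them. Can one test in time
$2^{\Oh(k)}n^{\Oh(1)}$ whether a given tree decomposition is $k$-lean?

\end{document}
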